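# Spectral rigidity of analytic surfaces without curvature assumptions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a real analytic metric with simple length spectrum on a closed surface of negative Euler characteristic admits no nontrivial analytic isospectral deformation, not even an infinitesimal one. Nothing is assumed about the curvature: conjugate points are allowed, and so are elliptic or degenerate closed geodesics. We first show that if the wave trace is stationary, then so is the contribution of each nontrivial free homotopy class (Chapter 1). We evaluate these contributions at zero energy, where they become integrals over the closed geodesics of the uniformizing metric (Chapter 2), and deduce the rigidity theorems (Chapter 3). Finally, we show that the hypothesis holds for almost every analytic metric in each conformal class (Chapter 4).

**Contents**

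Introduction

1. Wave traces of free homotopy classes
   - 1.1 Decomposition of the wave trace
   - 1.2 Analytic singularities and separation of the classes
2. The classes at zero energy
   - 2.1 From the wave kernel to the Green function
   - 2.2 Two injectivity results
3. Rigidity
   - 3.1 Infinitesimal spectral rigidity
   - 3.2 Analytic families
   - 3.3 Pairs and continuous families
4. Most analytic metrics are rigid

Bibliography

## Introduction

In this work we study real analytic metrics on a closed surface $M$ with $\chi(M)<0$. Our hypothesis is that closed geodesics of equal length are freely homotopic, up to orientation. This holds in particular if the length spectrum is simple. For such a metric $g$ we obtain

- infinitesimal spectral rigidity: an analytic variation of $g$ which fixes all but finitely many eigenvalues to first order is a Lie derivative of $g$ (Theorem 3.3);
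- triviality of every analytic isospectral family which contains $g$, with no hypothesis on the other members (Theorem 3.5);
- completeness of the squares of the eigenfunctions: no nonzero analytic function is orthogonal to all of them (Theorem 3.2).

The hypothesis is satisfied by most analytic metrics in each conformal class, in the sense of both category and measure (Theorem 4.2).

A family of metrics is called isospectral if the eigenvalues of the Laplacian on functions are constant along it, and trivial if its members are isometric. Nontrivial isospectral families were discovered by C. Gordon and E. Wilson [7]. D. Schueth [17] found such families even among left invariant metrics on compact simple Lie groups. In her introduction she records the question of whether most metrics are nevertheless infinitesimally spectrally rigid. On closed surfaces there are many isospectral pairs, for example by T. Sunada's method [19], but no nontrivial isospectral family is known. B. Osgood, R. Phillips and P. Sarnak proved that isospectral sets of surfaces are compact [14]; for the question of their finiteness see [16].

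The principal rigidity theorems for nonconstant curvature rely on hyperbolicity of the geodesic flow. V. Guillemin and D. Kazhdan [9] treated negatively curved surfaces, and C. Croke and V. Sharafutdinov [3] negatively curved manifolds. G. Paternain, M. Salo and G. Uhlmann [15] treated surfaces with Anosov geodesic flow. For nonlinear results in this setting see [8] and the recent papers [4], [12]. The deformation arguments use only the positions of the singularities of the wave trace [5]. These show that the variation of the metric integrates to zero over closed geodesics. One then solves a cohomological equation and applies an energy identity. The first of these steps needs hyperbolicity, and the second needs the absence of conjugate points.

A second line of work uses analyticity in place of hyperbolicity. S. Zelditch recovered certain analytic surfaces of revolution [21] and symmetric analytic plane domains [23] from the wave invariants of distinguished closed orbits; see the survey [22]. There, symmetry is needed to reduce the unknown to a single Taylor series in one variable.

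We use neither hyperbolicity nor symmetry, and we compute no wave invariants. The wave trace is a sum over free homotopy classes. The term of a nontrivial class vanishes for small times, and it is analytic away from the lengths occurring in that class. If the variation of the whole trace vanishes and different classes share no length, then the variation of each such term has no singularities at all, and so it vanishes identically. We may therefore evaluate it at zero energy. There the Laplacian of a surface is conformally invariant, and the geodesic flow of $g$ drops out of the problem. What remains is a question about the closed geodesics of the *hyperbolic* metric conformal to $g$, to which the theorem of Guillemin and Kazhdan applies.

Two ingredients have precedents. Separating the terms of a trace by analyticity goes back to G. Eskin, J. Ralston and E. Trubowitz [6], who did this for potentials on flat tori. The fact that a homotopy class detects its hyperbolic length at zero energy appears in the work of Y. Wang and Y. Xue [20] on the Brownian loop measure of G. Lawler and W. Werner [13].

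Our results do not settle the rigidity question in general. They say nothing about metrics or variations which are merely smooth, or about surfaces with $\chi\ge0$. We also do not claim that $g$ is determined by its spectrum. Remarks 3.8 show that the infinitesimal theorem fails without the hypothesis on lengths, on the sphere, and in higher dimensions.

## 1. Wave traces of free homotopy classes

In this chapter we decompose the wave trace, weighted by a differential operator, according to free homotopy classes. The main result is Theorem 1.6. Throughout, "analytic" means real analytic.

### 1.1 Decomposition of the wave trace

**Notation 1.1.** Let $M$ be a closed connected analytic surface with $\chi(M)<0$, not necessarily orientable, and let $g$ be an analytic metric on $M$.

(i) We denote by $\Delta\ge0$ the Laplacian of $g$, and by $\Pi_\lambda$ the orthogonal projection onto its $\lambda$-eigenspace in $L^2(M,g)$. Let $\tilde M$ be the universal cover and $\Gamma$ its deck group. Objects on $M$ and their lifts have the same names.

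(ii) Write $g=\rho\,\bar g$, where $\bar g$ has curvature $-1$. The function $\log\rho$ solves an elliptic equation with analytic data, so $\rho$ and $\bar g$ are analytic. We identify $(\tilde M,\bar g)$ with the hyperbolic plane and write $dA$ for its area element. The distance functions $d$ and $\bar d$ of $g$ and $\bar g$ on $\tilde M$ are bounded by constant multiples of each other.

(iii) Let $\Gamma_\gamma$ be the centralizer of $\gamma\in\Gamma$. If $\gamma\ne1$, then $\Gamma_\gamma$ is infinite cyclic and is also the centralizer of every nontrivial power of $\gamma$. Let $L$ be the hyperbolic translation length of $\gamma$, and let $r(x)$ be the signed hyperbolic distance from $x$ to its axis. If $\gamma$ preserves orientation, then

$$
\sinh\tfrac12\bar d(x,\gamma x)=\sinh\tfrac L2\,\cosh r(x). \tag{1}
$$

Otherwise (1) holds with $\sinh$ replaced by $\cosh$ on both sides. Thus the set

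$$
\{x\in\Gamma_\gamma\backslash\tilde M\mid d(x,\gamma x)\le T\}
$$

is compact and has area at most $Ce^{CT}$. For fixed $T$ it is nonempty for only finitely many conjugacy classes $[\gamma]$.

**Definition 1.2.** By a *class* we mean a free homotopy class of unoriented loops, that is, a set $\alpha=\{[\gamma],[\gamma^{-1}]\}$. The trivial class is included. Let $\Lambda_\alpha(g)$ be the set of lengths of the nonconstant closed $g$-geodesics in $\alpha$, primitive or not. It is a closed subset of $(0,\infty)$.

We call $g$ *homotopically simple* if the sets $\Lambda_\alpha(g)$ are pairwise disjoint. We say that $g$ has *simple length spectrum* if closed geodesics of equal length differ only by starting point and orientation. Clearly the second property implies the first.

**Notation and Remarks 1.3.** Let $P$ be a differential operator on $M$ with smooth coefficients.

(i) Let $U(t,x,y)$ be the distribution kernel of $\cos(t\sqrt\Delta)$ on $(\tilde M,g)$. By finite propagation speed it is supported in $\{d(x,y)\le|t|\}$. For a Schwartz function $\varphi$ on $\mathbb R$, the operator $\int\varphi(t)\cos(t\sqrt\Delta)\,dt$ has a smooth kernel $K_\varphi$. We write $P_xK_\varphi$ for the result of applying $P$ in the first variable. The spectral theorem and local elliptic estimates, which are uniform by cocompactness, give constants $C,N$ with

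$$
\sup_{x,y}|(P_xK_\varphi)(x,y)|\le C\sum_{i\le N}\|\varphi^{(i)}\|_{L^1}. \tag{2}
$$

(ii) Define an even distribution $W_\gamma^P$ on $\mathbb R$ by

$$
W_\gamma^P(\varphi):=\int_{\Gamma_\gamma\backslash\tilde M}(P_xK_\varphi)(x,\gamma x)\,dvol_g(x),\qquad \varphi\in C_c^\infty(\mathbb R).
$$

It depends only on $[\gamma]$, and for $\gamma\neq1$ it vanishes near $t=0$. On any bounded interval only finitely many conjugacy classes give a nonzero distribution.

(iii) The kernel of the corresponding operator on $M$ is $\sum_\gamma K_\varphi(x,\gamma y)$. Applying $P$, taking the trace and grouping conjugate elements, we obtain

$$
\sum_\lambda \operatorname{tr}(P\Pi_\lambda)\cos(t\sqrt\lambda)=\sum_{[\gamma]}W_\gamma^P(t), \tag{3}
$$

where $\lambda$ runs through the distinct eigenvalues.

### 1.2 Analytic singularities and separation of the classes

We use the following standard properties of the analytic wave front set $WF_A$. See [11, Sections 8.4–8.6], and [10], [18] for the propagation statement. All manifolds, maps, densities and coefficients here are analytic.

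**(A)** A distribution $u$ is analytic on an open set if $WF_A(u)$ has no points over that set. Differential operators do not enlarge $WF_A$. If $Qu=0$, then $WF_A(u)$ lies in the zero set of the principal symbol $q$ of $Q$. If moreover $q$ is real, then $WF_A(u)$ is invariant under the Hamiltonian flow of $q$ wherever the fiber derivative of $q$ is nonzero.

**(B)** If $\iota$ is an embedding whose conormal bundle misses $WF_A(u)$, then $WF_A(\iota^*u)\subseteq\iota^*WF_A(u)$.

**(C)** Let $u$ be a distribution on $\mathbb R\times Y$ whose support is proper over $\mathbb R$. If $(t;\sigma)\in WF_A(\int_Yu)$, then $(t,y;\sigma,0)\in WF_A(u)$ for some $y\in Y$. (The case of a manifold $Y$ follows from the Euclidean one by a proper analytic embedding.)

**Proposition 1.4.** *Let $P$ have analytic coefficients, let $\gamma\in\Gamma$, and let $\alpha$ be its class. Then $W_\gamma^P$ is analytic on $(0,\infty)\setminus\Lambda_\alpha(g)$.*

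*Proof.* Write covectors on $\mathbb R\times\tilde M\times\tilde M$ as $(t,x,y;\sigma,\xi,\eta)$. Identify vectors and covectors by $g$, and let $\Phi_s$ be the geodesic flow on $T^*\tilde M$.

The kernel $U$ is annihilated by both $\partial_t^2+\Delta_x$ and $\partial_t^2+\Delta_y$. By (A), we have $|\sigma|=|\xi|=|\eta|\ne0$ on $WF_A(U)$, and this set is invariant under two flows. Each flow replaces $t$ by $t-s\sigma$. The first applies $\Phi_s$ to $(x,\xi)$, and the second applies it to $(y,\eta)$.

Consider a point of $WF_A(U)$ with $t=0$. By finite propagation speed, $x=y$. Follow the first flow for time $s$ and the second for time $-s$. The resulting point again has $t=0$, so $\exp_y(s\xi)=\exp_y(-s\eta)$. Taking $s$ small gives $\xi=-\eta$. Every point of $WF_A(U)$ can be moved to $t=0$ by the first flow. Hence every such point satisfies

$$
(x,\xi)=\Phi_s(y,-\eta)\quad\text{for some $s$ with }|s|\,|\eta|=|t|. \tag{4}
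$$

The same holds for $P_xU$. Let $\iota(t,x)=(t,x,\gamma x)$. Its conormal vectors have $\sigma=0$, so (B) applies. The distribution $\iota^*(P_xU)$ descends to $\mathbb R\times(\Gamma_\gamma\backslash\tilde M)$. Its support is proper over $\mathbb R$, and its integral over the second factor is $W_\gamma^P$.

Suppose that $W_\gamma^P$ is not analytic at $t>0$. By (B) and (C), there is a point as in (4) with $y=\gamma x$ and $\xi+\gamma^*\eta=0$. This means that $\Phi_s(\gamma\cdot(x,\xi))=(x,\xi)$. The corresponding geodesic segment projects to a closed geodesic of length $t$ in the class $\alpha$. ∎

**Lemma 1.5.** *Let $0<T\le\infty$, and let $(D_\alpha)$ be a locally finite family of even distributions on $(-T,T)$. Suppose that there are pairwise disjoint closed sets $N_\alpha\subset(0,T)$ such that $D_\alpha$ is analytic on $(0,T)\setminus N_\alpha$. If $\sum_\alpha D_\alpha$ is analytic on $(0,T)$, then each $D_\alpha$ which vanishes near $0$ vanishes identically.*

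*Proof.* Near a point of $N_\alpha$, all the other terms are analytic, and only finitely many of them are nonzero. Since the sum is analytic there, so is $D_\alpha$. Thus $D_\alpha$ is analytic on all of $(0,T)$, and the identity theorem applies. ∎

**Theorem 1.6.** *Let $g$ be analytic and homotopically simple. Let $P$ have analytic coefficients, and suppose that $\operatorname{tr}(P\Pi_\lambda)=O(e^{-\varepsilon\sqrt\lambda})$ for some $\varepsilon>0$. Then*

$$
W_\gamma^P+W_{\gamma^{-1}}^P=0\qquad\text{for every }\gamma\ne1.
$$

*Proof.* By Weyl's law, the left side of (3) is holomorphic in the strip $|\operatorname{Im}t|<\varepsilon$. By Proposition 1.4 we can apply Lemma 1.5 with $T=\infty$, $N_\alpha=\Lambda_\alpha(g)$ and $D_\alpha=\sum_{[\gamma]\in\alpha}W_\gamma^P$. ∎

## 2. The classes at zero energy

Theorem 1.6 is an exact identity for all times, so it carries information about low energies as well as high ones. In Section 2.1 we convert it into an identity for the Green function. In Section 2.2 we show that the resulting transforms of functions and of quadratic differentials are injective. Analyticity plays no role in this chapter.

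### 2.1 From the wave kernel to the Green function

Let $H_s(x,y)>0$ be the heat kernel of $(\tilde M,g)$, and let $G=\int_0^\infty H_s\,ds$ be its minimal Green function. This is the limit of the Dirichlet Green functions of an exhaustion, and in dimension two these depend only on the conformal class. Therefore $G$ is the Green function of the hyperbolic plane:

$$
G(x,y)=-\frac1{2\pi}\log\tanh\frac{\bar d(x,y)}2=\frac1{4\pi}\log\Bigl(1+\frac1{S^2}\Bigr),\qquad S=\sinh\frac{\bar d(x,y)}2. \tag{5}
$$

For $\gamma\ne1$ put

$$
\Theta_\gamma^P(s):=\int_{\Gamma_\gamma\backslash\tilde M}(P_xH_s)(x,\gamma x)\,dvol_g,\qquad
J_\gamma^P:=\int_{\Gamma_\gamma\backslash\tilde M}(P_xG)(x,\gamma x)\,dvol_g.
$$

Let $\varphi_s(t)=(4\pi s)^{-1/2}e^{-t^2/4s}$. Fix a partition of unity $(\chi_j)_{j\in\mathbb Z}$ on $\mathbb R$ consisting of the integer translates of one function in $C_c^\infty((-1,1))$.

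**Lemma 2.1.** *The above integrals converge absolutely, and*

$$
\Theta_\gamma^P(s)=\sum_jW_\gamma^P(\chi_j\varphi_s),\qquad J_\gamma^P=\int_0^\infty\Theta_\gamma^P(s)\,ds.
$$

*In particular, under the hypotheses of Theorem 1.6 we have $J_\gamma^P+J_{\gamma^{-1}}^P=0$ for every $\gamma\ne1$.*

*Proof.* We have $H_s=K_{\varphi_s}=\sum_jK_{\chi_j\varphi_s}$. By (2), the function $(P_xK_{\chi_j\varphi_s})(x,\gamma x)$ is bounded by $C_se^{-j^2/8s}$. By 1.1(iii), its support in $\Gamma_\gamma\backslash\tilde M$ has area at most $Ce^{C|j|}$. This proves the assertions about $\Theta_\gamma^P$.

Choose $\delta>0$ with $d(x,\gamma x)\ge2\delta$ for all $x$. Suppose $d(x,y)\ge2\delta$. Extended by zero to $s\le0$, the function $H_s(\cdot,y)$ is a nonnegative solution of the heat equation on $\mathbb R\times B(x,\delta)$. Interior parabolic estimates give, uniformly in $s,x,y$,

$$
|(P_xH_s)(x,y)|\le C\int_{s-1}^s\int_{B(x,\delta)}H_{s'}(x',y)\,dvol_g(x')\,ds'.
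$$

Integrating in $s$ and using (5), we obtain

$$
\int_0^\infty|(P_xH_s)(x,y)|\,ds\le C\int_{B(x,\delta)}G(x',y)\,dvol_g(x')\le C'G(x,y).
$$

The same estimates justify the identity $\int_0^\infty P_xH_s\,ds=P_xG$ off the diagonal. By 1.1(iii) and (5), $G(x,\gamma x)\le C\cosh^{-2}r(x)$. In Fermi coordinates $(u,r)$ about the axis we have $dA=\cosh r\,du\,dr$, so this bound is integrable over $\Gamma_\gamma\backslash\tilde M$. Fubini's theorem finishes the proof. ∎

### 2.2 Two injectivity results

We need the following known theorem, and only for the metric $\bar g$.

**Theorem 2.2 ([9], [3]).** *On a closed negatively curved manifold, a smooth function whose integral over every closed geodesic vanishes is zero. The same is true for a smooth divergence free symmetric $2$-tensor $b$, where the integral over $c$ means $\int b(\dot c,\dot c)$.*

In the next two proofs $\gamma\ne1$ preserves orientation. Let $C_\gamma=\langle\gamma\rangle\backslash\tilde M$, and let $c_\gamma$ be the closed $\bar g$-geodesic of length $L$ defined by the axis of $\gamma$. Every closed $\bar g$-geodesic in $M$, traversed twice, arises in this way. For all $k\neq0$, the cylinder $C_\gamma$ is a finite cover of $\Gamma_{\gamma^k}\backslash\tilde M$. So an integral over the latter vanishes if and only if the lifted integral over $C_\gamma$ does.

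**Proposition 2.3.** *Let $f\in C^\infty(M)$, and suppose that*

$$
\int_{\Gamma_\gamma\backslash\tilde M}f(x)\,G(x,\gamma x)\,dA=0\qquad\text{for all }\gamma\ne1.
$$

*Then $f=0$.*

*Proof.* By (1) and (5), the functions $4\pi\sinh^2(kL/2)\,G(x,\gamma^kx)$ are bounded by $\cosh^{-2}r$ and converge to it as $k\to\infty$. Hence

$$
\int_{C_\gamma}f\cosh^{-2}r\,dA=0. \tag{6}
$$

We first compute the integral in (6) for an eigenfunction $e$ of $\Delta_{\bar g}$ on $M$, with eigenvalue $\mu\ge0$. Put $Dw=w''+\tanh r\cdot w'$. The function $E(r)=\int_0^Le(u,r)\,du$ solves $DE=-\mu E$. Its even part is therefore $E(0)\psi_\mu$, where $\psi_\mu$ is the even solution with $\psi_\mu(0)=1$. We have $\psi_0=1$. For $\mu>0$, the quantity $\psi_\mu'^2+\mu\psi_\mu^2$ is nonincreasing on $r\ge0$. Thus $|\psi_\mu|\le1$ and $|\psi_\mu'|\le\sqrt\mu$ in all cases, and

$$
\int_{C_\gamma}e\cosh^{-2}r\,dA=\kappa(\mu)\int_{c_\gamma}e,\qquad \kappa(\mu):=\int_{\mathbb R}\frac{\psi_\mu(r)}{\cosh r}\,dr. \tag{7}
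$$

The factor $\kappa(\mu)$ does not depend on $\gamma$, and $|\kappa(\mu)|\le\pi$.

We claim that $\kappa(\mu)>0$. For $j\ge1$ let $I_j=\int_{\mathbb R}\psi_\mu\cosh^{1-2j}r\,dr$, so that $I_1=\kappa(\mu)$. Direct calculation gives

$$
D(\cosh^{-2j}r)=(4j^2-2j)\cosh^{-2j}r-4j^2\cosh^{-2j-2}r.
$$

Multiply by $\psi_\mu\cosh r$ and integrate by parts. The boundary terms are $O(e^{(1-2j)|r|})$, so

$$
4j^2I_{j+1}=(4j^2-2j+\mu)\,I_j.
$$

All the $I_j$ therefore have the same sign. As $j\to\infty$, the normalized weights $\cosh^{1-2j}r$ concentrate at $r=0$, where $\psi_\mu=1$. Thus $I_j>0$ for large $j$, which proves the claim.

Now expand $f=\sum_ia_ie_i$ in eigenfunctions of $\Delta_{\bar g}$ with eigenvalues $\mu_i$, and put $f^\sharp=\sum_i\kappa(\mu_i)a_ie_i$. Both series converge in $C^\infty(M)$. By (6) and (7), the integral of $f^\sharp$ over every closed $\bar g$-geodesic vanishes. Theorem 2.2 gives $f^\sharp=0$. Since $\kappa>0$, all $a_i$ vanish. ∎

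**Proposition 2.4.** *Let $b$ be a smooth symmetric $2$-tensor on $M$ which is trace free and divergence free for $\bar g$. Put*

$$
B_\gamma:=\int_{\Gamma_\gamma\backslash\tilde M}\langle b,\operatorname{Hess}_xG\rangle(x,\gamma x)\,dA,
$$

*where the Hessian and the scalar product are those of $\bar g$. If $B_\gamma+B_{\gamma^{-1}}=0$ for all $\gamma\ne1$, then $b=0$.*

*Proof.* Write $G=F(\bar d)$, so that $F'=-1/(2\pi\sinh\bar d)$. Let $\nu$ be the $\bar g$-unit vector at $x$ pointing to $y$. Since $b$ is trace free,

$$
\langle b,\operatorname{Hess}_xG\rangle(x,y)=(F''-\coth\bar d\cdot F')\,b(\nu,\nu)=\frac{1+2S^2}{4\pi S^2(1+S^2)}\,b(\nu,\nu).
$$

Put $y=\gamma^kx$, multiply by $4\pi\sinh^2(kL/2)$, and let $k\to\pm\infty$. By (1), the resulting functions are bounded by $2\sup|b|\cdot\cosh^{-2}r$. They converge to $2\,b(\nu_\pm,\nu_\pm)\cosh^{-2}r$, where $\nu_\pm$ point to the two ends of the axis. The hypothesis therefore gives

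$$
\int_{C_\gamma}\bigl(b(\nu_+,\nu_+)+b(\nu_-,\nu_-)\bigr)\cosh^{-2}r\,dA=0. \tag{8}
$$

To evaluate the first term, use the upper half plane with $\gamma z=e^Lz$, and write $z=Re^{i\theta}$. Then $\cosh r=1/\sin\theta$, so $\cosh^{-2}r\,dA=R^{-1}dR\,d\theta$. The assumptions on $b$ mean that $b=\operatorname{Re}(q(z)\,dz^2)$ with $q$ holomorphic. Since $dz(\nu_+)=i\operatorname{Im}z$,

$$
b(\nu_+,\nu_+)=-\sin^2\theta\,\operatorname{Re}\bigl(e^{-2i\theta}z^2q(z)\bigr).
$$

The holomorphic function $z^2q$ is $\gamma$-invariant. By Cauchy's theorem, the integral $a=\int_1^{e^L}z^2q(z)\,dR/R$ is independent of $\theta$. Taking $\theta=\pi/2$ shows that $\operatorname{Re}a=\int b(\dot c_\gamma,\dot c_\gamma)$. As $\int_0^\pi\sin^2\theta\,e^{-2i\theta}d\theta=-\pi/4$, we obtain

$$
\int_{C_\gamma}b(\nu_+,\nu_+)\cosh^{-2}r\,dA=\frac\pi4\int b(\dot c_\gamma,\dot c_\gamma).
$$

Replacing $\gamma$ by $\gamma^{-1}$ shows that the second term in (8) has the same value. Thus $b$ integrates to zero over every closed $\bar g$-geodesic, and $b=0$ by Theorem 2.2. ∎

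## 3. Rigidity

We now combine the two preceding chapters. Section 3.1 contains the infinitesimal results, and Section 3.2 applies them to analytic families. Section 3.3 gives a version for families which are only continuous in the parameter.

### 3.1 Infinitesimal spectral rigidity

**Notation and Remarks 3.1.** For a symmetric $2$-tensor $h$ let $P_h=\frac d{ds}\big|_{s=0}\Delta_{g+sh}$. Explicitly,

$$
P_hf=\langle h,\operatorname{Hess}f\rangle+\langle\operatorname{div}h-\tfrac12d\operatorname{tr}h,\;df\rangle. \tag{9}
$$

For an eigenvalue $\lambda$ of $g$ put $\dot\lambda(h):=\operatorname{tr}(P_h\Pi_\lambda)$. By first order perturbation theory, this is the derivative at $s=0$ of the sum of those eigenvalues of $g+sh$ which issue from $\lambda$. A Lie derivative $h=\mathcal L_Xg$ has $\dot\lambda(h)=0$ for all $\lambda$.

**Theorem 3.2.** *Let $g$ be an analytic, homotopically simple metric on a closed surface with $\chi(M)<0$. If $f$ is an analytic function and $\operatorname{tr}(f\Pi_\lambda)=O(e^{-\varepsilon\sqrt\lambda})$ for some $\varepsilon>0$, then $f=0$.*

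*In particular, if $(\phi_j)$ is a real orthonormal basis of eigenfunctions and $\int_Mf\phi_j^2\,dvol_g=0$ for all but finitely many $j$, then $f=0$.*

*Proof.* Apply Theorem 1.6 and Lemma 2.1 to the operator of multiplication by $f$. Since $G(x,\gamma^{-1}x)=G(x,\gamma x)$ and $dvol_g=\rho\,dA$, the function $f\rho$ satisfies the hypothesis of Proposition 2.3. ∎

**Theorem 3.3.** *Let $g$ be an analytic, homotopically simple metric on a closed surface with $\chi(M)<0$. Let $h$ be an analytic symmetric $2$-tensor such that*

$$
\dot\lambda(h)=O(e^{-\varepsilon\sqrt\lambda})
$$

*for some $\varepsilon>0$. Then $h=\mathcal L_Xg$ for an analytic vector field $X$.*

*Proof.* Use the standard decomposition with respect to $\bar g$:

$$
\rho^{-1}h=\mathcal L_X\bar g+w\,\bar g+b,
$$

where $b$ is trace free and divergence free for $\bar g$. Taking the divergence of the trace free part gives an elliptic system for $X$ with analytic coefficients and analytic right side. Hence $X$ is analytic, and then so are $w$ and $b$. With $v=w-X(\log\rho)$ we have

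$$
h=\mathcal L_Xg+vg+\rho\,b.
$$

Subtracting $\mathcal L_Xg$ does not change $\dot\lambda(h)$. We may thus assume $h=vg+\rho b$, and we must show that $v$ and $b$ vanish.

In dimension two, multiplying a metric by a positive function divides its Laplacian by that function. Together with (9) for the metric $\bar g$, this gives

$$
P_hf=-v\,\Delta f+\rho^{-1}\langle b,\operatorname{Hess}_{\bar g}f\rangle_{\bar g}.
$$

Off the diagonal we have $\Delta_xG=0$. Thus $J_\gamma^{P_h}=B_\gamma$ for every $\gamma\ne1$. Theorem 1.6, Lemma 2.1 and Proposition 2.4 now give $b=0$.

It follows that $\dot\lambda(h)=-\lambda\operatorname{tr}(v\Pi_\lambda)$. By Theorem 3.2, $v=0$. ∎

**Corollary 3.4.** *Let $g$ be as in Theorem 3.3. Let $g_a$, with $a$ near $0$ in $\mathbb R^m$, be a smooth family with $g_0=g$. Suppose that the tensors $\partial g_a/\partial a_i|_{a=0}$ are analytic and linearly independent modulo Lie derivatives of $g$. Then, near $0$, the parameter $a$ is determined by finitely many eigenvalues of $g_a$. These may be chosen above any prescribed bound.*

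*Proof.* By Theorem 3.3, the linear forms $\dot\lambda$ with $\lambda$ above the bound have no common nonzero null vector in $\mathbb R^m$. Choose $m$ of them which are linearly independent. The corresponding sums of eigenvalues of $g_a$ are smooth in $a$. By the inverse function theorem, they are local coordinates. ∎

### 3.2 Analytic families

We call a family of metrics $g_\tau$ *analytic* if it is jointly analytic in the parameter and the point of $M$. Eigenvalues are numbered increasingly and with multiplicity.

**Theorem 3.5.** *Let $M$ be a closed surface with $\chi(M)<0$, and let $(g_\tau)_{\tau\in I}$ be an analytic family of metrics over an open interval. Suppose that one member is homotopically simple, and that $\lambda_j(g_\tau)$ is independent of $\tau$ for all but finitely many $j$. Then all the metrics $g_\tau$ are isometric.*

*Proof.* Say that $g=g_0$ is homotopically simple. We first show that $g_\tau$ is isometric to $g$ for small $\tau$.

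For a small vector field $X$ let $\Psi_X(x)=\exp^g_xX(x)$. Fix $0<\beta<1$. In local coordinates, $\Psi_X^*g_\tau$ is an analytic function of $\tau$, $x$, $X$ and the first derivatives of $X$. Hence

$$
(\tau,X)\longmapsto\operatorname{div}_g(\Psi_X^*g_\tau)
$$

is an analytic map from a neighbourhood of zero in $\mathbb R\times C^{2,\beta}$ to $C^{0,\beta}$, and it vanishes at zero. Its derivative in $X$ at zero is $X\mapsto\operatorname{div}_g\mathcal L_Xg$. This operator is elliptic and formally self-adjoint, and its kernel consists of the Killing fields. Since $\chi(M)<0$, the kernel is trivial and the operator is invertible.

The analytic implicit function theorem yields a convergent series $X(\tau)=\sum_{j\ge1}\tau^jX_j$ such that

$$
\hat g_\tau:=\Psi_{X(\tau)}^*g_\tau\qquad\text{satisfies}\qquad\operatorname{div}_g\hat g_\tau=0.
$$

Comparing coefficients expresses $\operatorname{div}_g\mathcal L_{X_j}g$ analytically in terms of $X_1,\dots,X_{j-1}$ and their derivatives. By induction and elliptic regularity, each $X_j$ is analytic on $M$. So is each Taylor coefficient of the curve $\hat g_\tau$, which is an analytic curve in $C^{1,\beta}$.

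Suppose this curve is not constant. Then

$$
\hat g_\tau=g+\tau^kh+O(\tau^{k+1})
$$

for some $k\ge1$ and some analytic tensor $h\ne0$ with $\operatorname{div}_gh=0$. The metrics $\hat g_\tau$ and $g_\tau$ are isometric. By the min-max principle, for all but finitely many $j$,

$$
\lambda_j(g+\tau^kh)=\lambda_j(\hat g_\tau)+O(\tau^{k+1})=\lambda_j(g)+O(\tau^{k+1}).
$$

Letting $\tau$ decrease to $0$, we find $\dot\lambda(h)=0$ for all large $\lambda$. By Theorem 3.3, $h$ is a Lie derivative of $g$. Being divergence free, it is also $L^2$-orthogonal to all Lie derivatives. Thus $h=0$, a contradiction. Therefore $\hat g_\tau=g$ for small $\tau$.

Finally, consider the set of $\tau\in I$ for which $g_\tau$ is isometric to $g$. It is closed by the Arzelà–Ascoli theorem. It is open by the argument just given, because homotopical simplicity is invariant under isometries. Hence it equals $I$. ∎

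### 3.3 Pairs and continuous families

In this section $M$ is orientable. We write $W_\gamma(g)$ and $\Theta_\gamma(g)$ for $W_\gamma^P$ and $\Theta_\gamma^P$ with $P=1$.

The number $\int_0^\infty\Theta_\gamma(g)(s)\,ds/s$ is the mass which the Brownian loop measure of $(M,g)$ assigns to the free homotopy class $[\gamma]$. This measure on unparametrized loops is conformally invariant ([13], [1]). For primitive $\gamma$ with translation length $L$ in the uniformizing metric, one has [20]

$$
\int_0^\infty\Theta_\gamma(g)(s)\,\frac{ds}s=\frac1{e^L-1}. \tag{10}
$$

**Proposition 3.6.** *If $W_\gamma(g)=W_\gamma(g')$ for all $\gamma\ne1$, then $g$ and $g'$ are isometric by a diffeomorphism homotopic to the identity.*

*Proof.* Lemma 2.1 gives $\Theta_\gamma(g)=\Theta_\gamma(g')$. By (10), the two uniformizing metrics have the same marked length spectrum, so they define the same point of Teichmüller space. After pulling back $g'$ by a diffeomorphism homotopic to the identity, we may write $g=\rho\bar g$ and $g'=\rho'\bar g$. The second formula of Lemma 2.1 shows that $\rho-\rho'$ satisfies the hypothesis of Proposition 2.3. ∎

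**Theorem 3.7.** *Let $M$ be a closed orientable surface of genus at least two.*

*(i) Let $g,g'$ be isospectral analytic metrics such that the sets $\Lambda_\alpha(g)\cup\Lambda_\alpha(g')$ are pairwise disjoint. Then $g$ and $g'$ are isometric.*

*(ii) Let $(g_\tau)_{\tau\in I}$ be an isospectral family of analytic, homotopically simple metrics over an interval, continuous in the $C^2$-topology. Then the family is trivial.*

*Proof.* Note that $W_\gamma=W_{\gamma^{-1}}$, since $K_\varphi$ is symmetric. For isospectral metrics $g,g'$, the distributions

$$
D_\alpha=\sum_{[\gamma]\in\alpha}\bigl(W_\gamma(g)-W_\gamma(g')\bigr)
$$

have sum zero by (3). Part (i) now follows from Proposition 1.4, Lemma 1.5 and Proposition 3.6.

For (ii), fix $T<\infty$ and $\tau_0\in I$. We claim that for $\tau$ near $\tau_0$ the sets

$$
N_\alpha=\bigl(\Lambda_\alpha(g_\tau)\cup\Lambda_\alpha(g_{\tau_0})\bigr)\cap(0,T)
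$$

are pairwise disjoint. Only finitely many classes are involved. If the claim failed along a sequence $\tau_i\to\tau_0$, then passing to a subsequence of the closed geodesics in question would produce two closed $g_{\tau_0}$-geodesics of equal length in different classes. This proves the claim.

By Lemma 1.5, the restriction of $W_\gamma(g_\tau)$ to $(-T,T)$ is locally constant in $\tau$ for each $\gamma\ne1$. It is therefore constant on $I$. Since $T$ was arbitrary, Proposition 3.6 applies. ∎

**Remarks 3.8.**

(i) Theorems 3.2 and 3.3 require some hypothesis on $g$. Let $g$ be an analytic metric invariant under a nontrivial involution, and let $f\ne0$ be an odd analytic function. The involution preserves every eigenspace, so $\operatorname{tr}(f\Pi_\lambda)=0$ and $\dot\lambda(fg)=0$ for all $\lambda$. But $fg$ is not a Lie derivative, because a surface with $\chi<0$ has no nonzero conformal vector fields. We do not know whether the hypothesis on lengths can be dropped from Theorem 3.5.

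(ii) On a simply connected manifold every metric is homotopically simple. Odd conformal variations of the round metric, given by spherical harmonics of degree at least three, thus show that Theorem 3.3 does not extend to $S^2$. Schueth's families on $\mathrm{SU}(n)$, $n\ge6$, show that neither Theorem 3.3 nor Theorem 3.5 extends to arbitrary closed manifolds [17].

## 4. Most analytic metrics are rigid

For smooth metrics, generic properties of closed geodesics are classical; see [2]. Their proofs use compactly supported perturbations, which are not available in the analytic category. We give a direct argument, which does not require the closed geodesics to be nondegenerate.

**Lemma 4.1.** *Let $g$ be a smooth metric on $M$, let $u\in C^\infty(M)$, and put $g_s=e^{2su}g$. Consider the set of $s\in\mathbb R$ for which $g_s$ has two closed geodesics $c,c'$ of equal length with $\int_cu\ne\int_{c'}u$. This set has measure zero.*

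*Proof.* It suffices to treat $s$ in a bounded open interval and lengths at most $T$. Choose $\delta>0$ below the injectivity radii of all these metrics, and choose $N$ with $T/N<\delta$. For $x=(x_i)_{i\in\mathbb Z/N}\in M^N$ put

$$
E(x,s)=N\sum_id_{g_s}(x_i,x_{i+1})^2.
$$

This function is smooth on the open set where all the distances involved are less than $\delta$. If $x$ consists of equally spaced points on a closed $g_s$-geodesic $c$ of length $\ell\le T$, then

$$
E=\ell^2,\qquad d_xE=0,\qquad\partial_sE=2\ell\int_cu.
$$

Let $F(x,x',s)=E(x,s)-E(x',s)$, and let $Z$ be the manifold $\{F=0,\ \partial_sF\ne0\}$. A pair $c,c'$ as in the statement gives a point of $Z$ at which $dF$ is a multiple of $ds$. Thus $s$ is a critical value of the projection $Z\to\mathbb R$, and Sard's theorem applies. ∎

Let $\mathcal B$ be a separable Banach space of analytic functions on $M$ which is continuously included in $C^\infty(M)$ and dense in $C^0(M)$. For example, given an analytic metric and $\varepsilon>0$, one may take the space of eigenfunction series $\sum a_j\phi_j$ with norm $\sum|a_j|e^{\varepsilon\sqrt{\lambda_j}}<\infty$.

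**Theorem 4.2.** *Let $g$ be any analytic metric on a closed surface with $\chi(M)<0$. There is a set $\mathcal N\subset\mathcal B$, which is meagre and is a null set for every nondegenerate Gaussian measure on $\mathcal B$, with the following property. For each $u\in\mathcal B\setminus\mathcal N$, the metric $e^{2u}g$ has simple length spectrum. It is therefore infinitesimally spectrally rigid in the sense of Theorem 3.3, and it lies in no nontrivial analytic isospectral family.*

*Proof.* Let $\mathcal N$ be the set of $u$ for which the length spectrum of $e^{2u}g$ is not simple. Let $(u_j)$ be any sequence with dense span in $\mathcal B$; its span is then also dense in $C^0(M)$.

Two geometrically distinct closed geodesics meet in finitely many points. So the arc length measure of a closed geodesic determines it up to starting point and orientation. It follows that $\mathcal N$ is the union of the sets $\mathcal N_{j,n}$, where $\mathcal N_{j,n}$ consists of those $u$ for which $e^{2u}g$ has two closed geodesics $c,c'$ of equal length at most $n$ with

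$$
\Bigl|\int_cu_j-\int_{c'}u_j\Bigr|\ge\frac1n.
$$

Each $\mathcal N_{j,n}$ is closed by the Arzelà–Ascoli theorem. By Lemma 4.1, it meets every line parallel to $u_j$ in a set of measure zero. In particular it has empty interior, so $\mathcal N$ is meagre.

Given a nondegenerate Gaussian measure $m$, choose the $u_j$ in its Cameron–Martin space, which is dense in $\mathcal B$. By Fubini's theorem, $m(\mathcal N_{j,n}-su_j)=0$ for almost every $s$. Translation by $su_j$ preserves the null sets of $m$. Hence $m(\mathcal N_{j,n})=0$, and so $m(\mathcal N)=0$.

The last assertion follows from Theorems 3.3 and 3.5. ∎

**Remark 4.3.** Analytic metrics are dense among smooth ones, so the metrics of Theorem 4.2 are $C^\infty$-dense in the space of all metrics on $M$. They thus occur in the nonempty open set of metrics with conjugate points, and also among metrics with contractible or elliptic closed geodesics. None of these is covered by [9], [3] or [15].
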